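\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The multilinear polynomial Carleson theorem]{Multilinear Muckenhoupt classes and the polynomial Carleson theorem on $\R^n$ and $\Z^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the maximal polynomial modulations of an $m$-linear Calder\'on-Zygmund operator are dominated by sparse operators, both on $\R^n$ and on $\Z^n$. The phase runs over all real polynomials of a given degree in the $mn$ variables, linear and mixed terms included. As a consequence we obtain weighted and vector-valued inequalities for all the multilinear Muckenhoupt classes $A_{\vec p}$, also in the quasi-Banach range. For $m=1$ the result on the lattice is the discrete polynomial Carleson theorem, for every $1<p<\infty$ and every $A_p$ weight. To our knowledge, even the unweighted discrete estimate was available only for linear phases and for phases without linear terms. The proof uses no form of Carleson's theorem, and Weyl's inequality is its only arithmetic ingredient.
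\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Carleson and Hunt \cite{Car,Hunt}, the Hilbert transform stays bounded on $L^p$, $1<p<\infty$, if the function is modulated by a linear phase which may change from point to point. Sj\"olin \cite{Sj} extended this to singular integrals on $\R^n$, and Stein asked whether the linear phases can be replaced by all the polynomials of a given degree. Stein and Wainger \cite{SW} treated polynomials without linear terms. The full problem was solved by Lie \cite{Lie} on the line and by Zorin-Kranich \cite{ZK} for general Calder\'on-Zygmund kernels. The weighted theory of Carleson operators began with \cite{HY} and now rests on sparse bounds, see \cite{DL}.

For operators acting on several functions the relevant weights are those of \cite{LOPTT}. If $\vec p=(p_1,\dots,p_m)$ with $1<p_i<\infty$, and $\frac1p=\sum_i\frac1{p_i}$, then $\vec w=(w_1,\dots,w_m)$ belongs to $A_{\vec p}$ when
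\[
[\vec w]_{A_{\vec p}}=\sup_Q\,\av{w}_Q^{1/p}\prod_{i=1}^m\av{w_i^{1-p_i'}}_Q^{1/p_i'}<\infty,
\qquad w=\prod_{i=1}^m w_i^{p/p_i}.
\]
Here $\av{g}_Q$ is the average of $g$ on the cube $Q$. Li, Martell and Ombrosi \cite{LMO} proved that Rubio de Francia extrapolation holds in these classes, and also in the smaller classes $A_{\vec p,\vec r}$ which arise for the bilinear Hilbert transform \cite{CPO}. Their theorem produces all the weighted estimates from those at a single exponent, and so the difficulty moves to the starting estimate. For modulation invariant operators this difficulty is serious, and one would like to know how much invariance is compatible with the whole class $A_{\vec p}$. The basic test is the maximal modulation of a multilinear Calder\'on-Zygmund operator. Li and Muscalu \cite{LM} proved its unweighted boundedness for linear phases and Coifman-Meyer symbols. We are not aware of a multilinear result for the class of all polynomial phases.

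On the integer lattice the problem is already present for one function and no weights. Linear phases reduce to the Euclidean case by transference. Krause and Roos \cite{KR1,KR2} handled the phases $\lambda|y|^{2d}$, and Krause \cite{Kr} all polynomials without linear terms, by combining the circle method with \cite{SW}. As far as we know, the discrete counterpart of Stein's question has remained open. Two simple observations show what is in the way. First, the average of $e^{2\pi i y^2/q}$ over any long interval of integers has modulus close to $q^{-1/2}$ when $q$ is odd. Thus two very different phases may correlate at all large scales, which never happens on $\R^n$. Second, once linear terms are allowed the operator is invariant under modulations, and the major arcs have no fixed location. With two functions there is a third obstacle: a mixed term such as $y_1y_2/q$ cannot be absorbed into the functions, and it is not an error term at any scale.

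In this paper we settle the Euclidean and the discrete problems at the same time, for any number of functions and for all $A_{\vec p}$ weights.

\medskip

We fix some notation. Throughout, $m,n,d\ge1$ and $\G$ is either $\R$ or $\Z$. Integrals, averages and $|E|$ refer to Lebesgue measure in the first case and to counting measure in the second. We write $e(t)=e^{2\pi it}$ and $\av{g}_{s,Q}=\av{|g|^s}_Q^{1/s}$. We use the maximum norm in $\R^n$, and for $\vec y=(y_1,\dots,y_m)\in(\R^n)^m$ we set $\rho=\rho(x,\vec y)=\max_i|x-y_i|$.

Let $K$ be the kernel of an $m$-linear Calder\'on-Zygmund operator on $\R^n$. That is, the operator is bounded for one H\"older tuple of exponents in $(1,\infty)$, and for some $0<\delta\le1$
\begin{equation}\label{kernel}
|K(x,\vec y)|\le \frac{C}{\rho^{mn}},
\qquad
|K(x,\vec y)-K(x',\vec y\,')|\le \frac{C\Delta^\delta}{\rho^{mn+\delta}},
\end{equation}
the latter whenever $\Delta=\max\{|x-x'|,|\vec y-\vec y\,'|\}\le\rho/4$. Let $\mathcal P_N$ be the space of real polynomials of degree at most $d$ in $N$ variables. For $x\in\G^n$ and functions $f_i$ on $\G^n$ define
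\begin{equation}\label{defC}
\mathcal C_d(\vec f\,)(x)=\sup_{P\in\mathcal P_{mn}}\,\sup_{\epsilon>0}\,
\Big|\int_{\rho(x,\vec y)>\epsilon}K(x,\vec y)\,e(P(\vec y))\prod_{i=1}^m f_i(y_i)\,d\vec y\,\Big|,
\end{equation}
where $\vec y$ ranges over $(\G^n)^m$. Both suprema can be restricted to countable sets.

The dyadic cubes are the cubes $2^k(a+[0,1)^n)$ with $a\in\Z^n$ and $k\in\Z$. When $\G=\Z$ we require $k\ge0$, and a cube is identified with its lattice points when we integrate. A family $\mathcal S$ of cubes is sparse if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\mathcal S$, with $|E_Q|\ge|Q|/2$.

Our main result is the following.

\begin{Theorem}\label{main}
Let $\G=\R$ or $\G=\Z$, and let $1<s\le2$. Given bounded and compactly supported functions $f_1,\dots,f_m$ on $\G^n$, there is a sparse family $\mathcal S$ of dyadic cubes such that
\begin{equation}\label{sparse}
\mathcal C_d(\vec f\,)(x)\le C\,\Gamma_s\sum_{Q\in\mathcal S}\Big(\prod_{i=1}^m\av{f_i}_{s,3Q}\Big)\chi_Q(x),
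\qquad x\in\G^n.
\end{equation}
Here $\Gamma_s=s'$ if $m=1$, $\Gamma_s=(s')^{4m-1}$ if $m\ge2$, and $C$ depends only on $m$, $n$, $d$ and the Calder\'on-Zygmund constants of $K$.
\end{Theorem}

Together with \cite{LMO}, this gives $\mathcal C_d$ the same strong type weighted theory as the unmodulated operator.

\begin{Corollary}\label{weighted}
Let $\G=\R$ or $\G=\Z$, let $1<p_1,\dots,p_m<\infty$ and let $\vec w\in A_{\vec p}$ on $\G^n$. Then
\[
\|\mathcal C_d(\vec f\,)\|_{L^p(w)}\lesssim\prod_{i=1}^m\|f_i\|_{L^{p_i}(w_i)}.
\]
If moreover $1<t_1,\dots,t_m<\infty$ and $\frac1t=\sum_i\frac1{t_i}$, then
\[
\Big\|\Big(\sum_k\mathcal C_d(f_1^k,\dots,f_m^k)^t\Big)^{\frac1t}\Big\|_{L^p(w)}
\lesssim\prod_{i=1}^m\Big\|\Big(\sum_k|f_i^k|^{t_i}\Big)^{\frac1{t_i}}\Big\|_{L^{p_i}(w_i)}.
\]
\end{Corollary}

We single out the case $m=1$, $\G=\Z$, which is the discrete polynomial Carleson theorem.

\begin{Corollary}\label{discrete}
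Let $K$ be the convolution kernel of a Calder\'on-Zygmund operator on $\R^n$, for instance $K(y)=1/y$ on the line. For every $d\ge1$, $1<p<\infty$ and $w\in A_p(\Z^n)$,
\[
\bigg\|\sup_{P\in\mathcal P_n}\sup_{N\ge1}\Big|\sum_{0<|y|\le N}f(x-y)\,e(P(y))K(y)\Big|\bigg\|_{\ell^p(w)}\lesssim\|f\|_{\ell^p(w)}.
\]
\end{Corollary}

\begin{Remark}
One cannot take $s=1$ in \eqref{sparse}, because the Carleson operator is not of weak type $(1,1)$. In general the class $A_{\vec p}$ cannot be enlarged either, since it is already necessary for the multilinear Riesz transforms \cite{LOPTT}.
\end{Remark}

\begin{Remark}
The regularity \eqref{kernel} is essential in our argument. We do not treat kernels carried by lower dimensional sets, such as that of the bilinear Hilbert transform. For recent work on modulated operators of that kind see \cite{HL,Lie2}.
\end{Remark}

Let us describe the proof. Its architecture goes back to Carleson \cite{Car}, rather than to the later arguments on which \cite{Lie,ZK,LM} are built. One sorts the scales according to the size of the local Fourier coefficients, replaces the phase by one of a few selected phases, and controls all of these by an exponential estimate and a union bound. A reduction to the packing of individual coefficients also appears in the recent extension of Carleson's theorem to UMD spaces \cite{UMD}.

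Our main observation is that this scheme is insensitive to polynomial losses. At size $2^{-j}$ we can afford $2^{Cj}$ phases, since the union bound costs only their logarithm. Hence every rational perturbation with denominator at most $2^{Cj}$ can simply be added to the list, and no decomposition of multipliers into arcs is needed. The mixed terms require a second idea. We freeze all the variables but one, and prove that a phase is either globally close to a selected one, or almost all of its slices in some direction have small coefficients (Lemma \ref{slices}). In the latter case we split the frozen variables into residue classes. Uniformly in the denominator, this costs only a power of $j$ (Lemma \ref{classes}).

The paper is organized as follows. Section \ref{sec:app} derives the corollaries and gives applications to ergodic series and commutators. Section \ref{sec:aux} contains the facts about polynomials and unmodulated singular integrals that we need. Theorem \ref{main} is proved in Section \ref{sec:proof}.

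\section{Applications}\label{sec:app}

\subsection{Weighted and vector-valued inequalities}

We use the following consequence of multilinear extrapolation, which is \cite[Corollary 2.15]{LMO} with $\vec r=(s,\dots,s,1)$. For $m=1$ it is classical. Suppose that an operator $T$ on $\R^n$, not necessarily multilinear, satisfies
\begin{equation}\label{form}
\int|T(\vec f\,)|\,|h|\lesssim\sup_{\mathcal S}\sum_{Q\in\mathcal S}|Q|\,\av{h}_{1,Q}\prod_{i=1}^m\av{f_i}_{s,Q}
\end{equation}
for $f_i,h\in C_c^\infty$, the supremum being over sparse subfamilies of dyadic grids with a fixed sparsity constant. Then $T$ satisfies both inequalities of Corollary \ref{weighted}, for test functions, whenever $p_i,t_i>s$ and $\vec w\in A_{\vec p,\vec r}$. For this $\vec r$ the class $A_{\vec p,\vec r}$ is just $A_{\vec p/s}$.

\begin{proof}[Proof of Corollary \ref{weighted}]
Let $\G=\R$. The tripled dyadic cubes are contained in $3^n$ dyadic grids \cite{LN}, so \eqref{sparse} implies \eqref{form} for every $1<s\le2$. By \cite[Lemma 6.1]{LOPTT}, each $\vec w\in A_{\vec p}$ belongs to $A_{\vec p/s}$ for all $s$ close enough to $1$. This gives the result for test functions.

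To pass to general functions, let $B_k$ be the cube with center $x$ and side $2^k\epsilon$. By H\"older's inequality,
\[
\int_{\rho>\epsilon}|K|\prod_i|f_i|\lesssim\sum_{k\ge1}\prod_i\av{f_i}_{1,B_k}
\le[\vec w]_{A_{\vec p}}\sum_{k\ge1}w(B_k)^{-\frac1p}\prod_i\|f_i\|_{L^{p_i}(w_i)}.
\]
The series converges because $w\in A_\infty$. So each integral in \eqref{defC} depends continuously on $\vec f$, and we conclude by density and Fatou's lemma.

Let now $\G=\Z$. For $f$ on $\R^n$ and $y\in\Z^n$ put $f^\sharp(y)=\int_{y+[0,1)^n}f$. By Jensen's inequality the operator $\vec f\mapsto\mathcal C_d(f_1^\sharp,\dots,f_m^\sharp)(\lfloor x\rfloor)$ on $\R^n$ satisfies \eqref{form}. The weights $w_i(\lfloor x\rfloor)$ are in $A_{\vec p}$ on $\R^n$. It remains to apply the previous argument to the functions $\sum_yf_i(y)\psi(\cdot-y)$, where $\psi\in C_c^\infty((0,1)^n)$ has integral one.
\end{proof}

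\subsection{Discrete and ergodic series}

For fixed $x$, the function $y\mapsto P(x-y)$ belongs to $\mathcal P_n$, and a sum over $0<|y|\le N$ is a difference of two of the truncations in \eqref{defC}. Thus Corollary \ref{discrete} is a particular case of Corollary \ref{weighted}. Calder\'on's transference principle \cite{Cal} then gives the following.

\begin{Corollary}
Let $\tau$ be an invertible measure preserving transformation of a $\sigma$-finite measure space. For $d\ge1$ and $1<p<\infty$,
\[
\bigg\|\sup_{P\in\mathcal P_1}\sup_{N\ge1}\Big|\sum_{0<|k|\le N}\frac{e(P(k))}{k}\,f\circ\tau^k\Big|\bigg\|_{L^p}\le C_{p,d}\|f\|_{L^p}.
\]
\end{Corollary}

\subsection{Commutators with BMO functions}

Let $\G=\R$ and $m\ge2$. Given $b_1,\dots,b_m\in\mathrm{BMO}$ and a multi-index $\alpha$, let $\mathcal C_{d,\mathbf b,\alpha}$ be defined by \eqref{defC} with $K$ replaced by $K(x,\vec y)\prod_i(b_i(x)-b_i(y_i))^{\alpha_i}$.

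\begin{Corollary}
If $1<p_1,\dots,p_m<\infty$, $\vec w\in A_{\vec p}$, and the $f_i$ are bounded and compactly supported, then
\[
\|\mathcal C_{d,\mathbf b,\alpha}(\vec f\,)\|_{L^p(w)}\lesssim\prod_{i=1}^m\|b_i\|_{\mathrm{BMO}}^{\alpha_i}\|f_i\|_{L^{p_i}(w_i)}.
\]
\end{Corollary}

Indeed, let $P$ and $\epsilon$ be measurable functions of $x$ with finitely many values. The resulting $m$-linear operator satisfies the $A_{\vec p}$ estimates uniformly in this choice. By \cite[Section 2.5]{LMO} such estimates pass to all the commutators of an $m$-linear operator. Monotone convergence finishes the proof.

\section{Auxiliary results}\label{sec:aux}

From now on $C$ denotes constants that depend only on $m$, $n$, $d$ and the Calder\'on-Zygmund constants of $K$.

\subsection{Flat polynomials}

For $P\in\mathcal P_N$ and a cube $B\subset\R^N$, let $\|P\|_B$ be the oscillation of $P$ over the real points of $B$. The equivalence of norms in finite dimension and scaling give, for $B\subset B'$,
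\begin{equation}\label{scaling}
\|P\|_B\le C\,\frac{\ell(B)}{\ell(B')}\,\|P\|_{B'},
\qquad
\|P\|_{B'}\le C\Big(\frac{\ell(B')}{\ell(B)}\Big)^d\|P\|_B.
\end{equation}

If $\G=\Z$ and $q\ge1$ is an integer, we call a polynomial \emph{$q$-rational} if its coefficients lie in $q^{-1}\Z$. If $\G=\R$ we make the following conventions. Only $q=1$ is allowed, the only rational polynomial is $0$, and the only residue class is $\R^n$ itself. Moreover, any requirement that a side length exceed $q$, or a bound for $q$, is to be ignored.

Given $W\ge1$, we say that $P$ is \emph{$W$-flat on $B$} if
\[
P=r+P',\qquad r\text{ is $q$-rational for some }q\le W,\qquad\|P'\|_B\le W.
\]
Flatness passes to subcubes and, with the loss in \eqref{scaling}, to larger cubes. It is preserved when some variables are given fixed values in $\G$ within the cube. The sum of a $W$-flat and a $W'$-flat polynomial is $2WW'$-flat. If $qP$ is $W$-flat then $P$ is $qW$-flat. When $\G=\Z$, every polynomial is $C\ell(B)^d$-flat on a cube $B$ with integer vertices: expand about a vertex and remove the integer parts of the coefficients.

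We need the following standard inverse form of the inequalities of van der Corput and Weyl.

\begin{Lemma}\label{weyl}
Let $B\subset\R^N$ be a cube, with integer vertices if $\G=\Z$. If $P\in\mathcal P_N$ and $|\av{e(P)}_B|\ge\eta>0$, then $P$ is $C\eta^{-C}$-flat on $B$, where $C=C(N,d)$.
\end{Lemma}

For $\G=\R$ see \cite[Proposition 2.1]{SW}. For $\G=\Z$ this is the case of the circle in \cite[Theorem 8.6]{GTao}, with all side lengths equal.

\subsection{Truncated singular integrals}

For a function $F$ on $(\G^n)^m$ and dyadic cubes $R\subset Q$, put
\[
S(F;Q,R)=\sup_{z\in R}\Big|\int_{(3Q)^m\setminus(3R)^m}K(z,\vec y)F(\vec y)\,d\vec y\,\Big|.
\]
We identify a tuple $\vec g$ with the function $\prod_lg_l(y_l)$. The quantity $S$ is sublinear in $F$, and for $R\subset Q'\subset Q$
\begin{equation}\label{triangle}
\begin{aligned}
S(F;Q,R)&\le S(F;Q,Q')+S(F;Q',R),\\
S(F;Q',R)&\le S(F;Q,Q')+S(F;Q,R).
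\end{aligned}
\end{equation}

The boundedness of the operator enters only through the weak type estimate for Lerner's grand maximal truncation \cite{Ler,Li}:
\begin{equation}\label{weak}
\Big|\Big\{x\in Q:\sup_{x\in R\subset Q}S(\vec g;Q,R)>\lambda\Big\}\Big|
\le C|Q|\Big(\frac1\lambda\prod_{l=1}^m\av{g_l}_{1,3Q}\Big)^{\frac1m}.
\end{equation}
To recall why it holds, take the $g_l$ supported in $3Q$. For $\G=\R$, \eqref{kernel} bounds the supremum by $T_*(\vec g)+C\prod_lMg_l$. Here $T_*$ is the unmodulated maximal truncation and $M$ is the Hardy-Littlewood maximal operator. Both terms map $L^1\times\dots\times L^1$ into $L^{1/m,\infty}$, see \cite{GT}. For $\G=\Z$, extend each $g_l$ as a constant to the unit cubes. The sum and the integral defining $S$ then differ by at most $C\sum\rho^{-mn-\delta}\prod_l|g_l(y_l)|$, summed over $\vec y\notin(3R)^m$. This is at most $C\prod_lMg_l$ at every point of $R$, so the discrete case follows.

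Next we look at a single scale. Let $Q'$ be a dyadic child of $Q$ and let $z\in Q'$. On $(3Q)^m\setminus(3Q')^m$ we have $\rho(z,\vec y)\ge\ell(Q)/2$, and therefore
\begin{equation}\label{one}
S(F;Q,Q')\le C\av{|F|}_{(3Q)^m}.
\end{equation}
If all the variables but $y_i$ are frozen in $3Q$, the section $\Omega$ of this region is either $3Q$ or $3Q\setminus3Q'$. In both cases it is a union of dyadic cubes of side $\ell(Q)/2$. For a dyadic cube $J\subset\Omega$ with $\ell(J)\le\ell(Q)/2$, \eqref{kernel} gives
\begin{equation}\label{osc}
\operatorname*{osc}_{y_i\in J}K(z,\vec y)\le C\Big(\frac{\ell(J)}{\ell(Q)}\Big)^\delta|Q|^{-m}.
\end{equation}

Fix an integer $\kappa\ge1/\delta$. For $j\ge1$, let $\mathcal D_j(Q)$ be the family of dyadic cubes $R\subset3Q$ with $2^{-\kappa j}\ell(Q)\le\ell(R)\le\ell(Q)$. We say that $g$ is \emph{$j$-small at $Q$} if
\[
|\av{g}_R|\le2^{-j}\qquad\text{for all }R\in\mathcal D_j(Q).
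\]
Split $\Omega$ into the smallest cubes of $\mathcal D_j(Q)$. On each of them the kernel oscillates by at most $C2^{-j}|Q|^{-m}$, by \eqref{osc} or because the cube is a single lattice point. Hence, if $g$ is $j$-small at $Q$,
\begin{equation}\label{onesmall}
\Big|\int_\Omega K(z,\vec y)g(y_i)\,dy_i\Big|\le C2^{-j}|Q|^{1-m}\big(1+\av{g}_{1,3Q}\big).
\end{equation}

The next lemma says that this gain survives the summation over scales. It is a local version of Hunt's exponential good-$\lambda$ inequality \cite{Hunt2}.

\begin{Lemma}\label{tree}
Let $g_1,\dots,g_m$ be bounded functions, $\lambda_1,\dots,\lambda_m>0$, $1\le i\le m$ and $j\ge0$. Let $\mathcal F$ be the family of dyadic cubes $Q$ such that $\av{g_l}_{1,3Q}\le\lambda_l$ for all $l$ and, in case $j\ge1$, $g_i/\lambda_i$ is $j$-small at $Q$. Call a dyadic cube $R\subset Q_*$ \emph{accessible} from $Q_*$ if every dyadic $Q$ with $R\subsetneq Q\subset Q_*$ is in $\mathcal F$.

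Then for every dyadic $Q_*$ and every integer $\Lambda\ge1$ there is a set $E\subset Q_*$, with $|E|\le2^{-\Lambda}|Q_*|$, such that
\[
S(\vec g;Q_*,R)\le C\Lambda\,2^{-j}\prod_{l=1}^m\lambda_l
\]
for all $R\not\subset E$ accessible from $Q_*$.
\end{Lemma}

\begin{proof}
We may take all $\lambda_l=1$. Let $\mathcal B(Q_*)$ consist of the maximal accessible cubes $R$ with $S(\vec g;Q_*,R)>C_02^{-j}$. We claim that, for $C_0$ large,
\begin{equation}\label{half}
\sum_{R\in\mathcal B(Q_*)}|R|\le\tfrac12|Q_*|.
\end{equation}

Suppose this is known. The parent of $R\in\mathcal B(Q_*)$ lies in $\mathcal F$ and is not selected. So \eqref{triangle}, \eqref{one} and \eqref{onesmall} give $S(\vec g;Q_*,R)\le C2^{-j}$. Repeat the selection inside each such $R$, and let $E$ be the union of the cubes of generation $\Lambda$. An accessible cube not contained in $E$ lies in fewer than $\Lambda$ selected cubes, and the lemma follows from \eqref{triangle}.

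We prove \eqref{half}. If $Q_*\notin\mathcal F$ there is nothing to show, and if $j=0$ the claim is \eqref{weak}. So let $Q_*\in\mathcal F$ and $j\ge1$. Keep in $\mathcal F$ only the cubes accessible from $Q_*$. By a limiting argument we can also discard those below a fixed size. Then $\mathcal F$ is finite and contains the ancestors, up to $Q_*$, of its members.

Start with the $3^n$ dyadic cubes of side $\ell(Q_*)$ in $3Q_*$. Replace a cube $J$ by its children, if it has any, whenever $J\subset3Q$ for some $Q\in\mathcal F$ with $\ell(J)\le\ell(Q)<2^{\kappa j}\ell(J)$. The process stops at a partition $\mathcal J$ of $3Q_*$ with two properties.
\begin{itemize}
\item[(a)] Each $J\in\mathcal J$ is in $\mathcal D_j(Q)$ for some $Q\in\mathcal F$. Hence $|\av{g_i}_J|\le2^{-j}$.
\item[(b)] If $J\in\mathcal J$ meets $3Q$ with $Q\in\mathcal F$, then either $J$ is a single lattice point or $\ell(J)\le2^{-\kappa j}\ell(Q)$.
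\end{itemize}
The first is clear from the construction. If the second failed, $J$ would have been split because of $Q$ or, in case $\ell(Q)<\ell(J)$, because of the ancestor of $Q$ with side $\ell(J)$.

On $3Q_*$ write $g_i=u+v$, where $u=\sum_{J\in\mathcal J}\av{g_i}_J\chi_J$. Let $\vec g_u$ and $\vec g_v$ be the tuples obtained by putting $u$ and $v$ in the place of $g_i$. By (a) and \eqref{weak}, the cubes $R$ with $S(\vec g_u;Q_*,R)>C_02^{-j}/2$ cover at most a quarter of $Q_*$ when $C_0$ is large.

The function $v$ has mean zero on each $J$. By (b) and \eqref{osc}, for $Q\in\mathcal F$ and any child $Q'$,
\[
S(\vec g_v;Q,Q')\le\beta_Q:=\frac{C}{|Q|}\sum_{J}\Big(\frac{\ell(J)}{\ell(Q)}\Big)^\delta\int_J|v|,
\]
where the sum is over the $J\in\mathcal J$ with $J\subset3Q$ and $\ell(J)\le2^{-\kappa j}\ell(Q)$. A given $J$ lies in $3Q$ for at most $3^n$ cubes $Q$ of each size. Consequently
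\[
\int\sum_{Q\in\mathcal F}\beta_Q\chi_Q\le C2^{-\kappa j\delta}\int_{3Q_*}|v|\le C2^{-j}|Q_*|.
\]
If $R$ is accessible, then $S(\vec g_v;Q_*,R)\le\sum_{Q\in\mathcal F}\beta_Q\chi_Q$ on $R$. By Chebyshev's inequality, the accessible cubes with $S(\vec g_v;Q_*,R)>C_02^{-j}/2$ also cover at most a quarter of $Q_*$. This proves \eqref{half}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Write
\[
S_P(Q,R)=S(e(P)\vec f;Q,R),\qquad
S^*(Q,R)=\sup_{P\in\mathcal P_{mn}}S_P(Q,R),
\]
and $\pi(Q)=\prod_i\av{f_i}_{s,3Q}$. The theorem will follow from a local statement.

\begin{Proposition}\label{local}
For every dyadic cube $Q_0$ there is a set $E\subset Q_0$, with $|E|\le|Q_0|/2$, such that
\[
S^*(Q_0,R)+\pi(R)\le C\,\Gamma_s\,\pi(Q_0)
\]
for every dyadic $R\subset Q_0$ which is not contained in $E$.
\end{Proposition}

We prove it in four steps. First we select the relevant phases of the individual functions. Then we compare a phase in $mn$ variables with its slices. In the third step we build the exceptional set, and in the fourth we sum over the scales. A last step deduces Theorem \ref{main}.

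We may assume that $\av{f_i}_{s,3Q_0}=1$ for all $i$. Let $\mathcal G$ be the family of dyadic $Q\subset Q_0$ such that $\av{f_i}_{s,3Q'}\le A_0$ for all $i$ and all dyadic $Q'$ with $Q\subset Q'\subset Q_0$. Let $E^0$ be the union of the remaining dyadic subcubes of $Q_0$. By the maximal theorem, we can fix $A_0\ge1$, independent of $s$, so that $|E^0|\le|Q_0|/8$. For $j\ge1$ we set
\[
\nu_j=s'j.
\]
All the losses at level $j$ will be of the form $2^{C\nu_j}$.

\subsection{Step 1: Selection of phases}

A \emph{top} is a pair $t=(Q_t,P_t)$, where $Q_t\subset Q_0$ is dyadic and $P_t\in\mathcal P_n$.

\begin{Lemma}\label{tops}
There are numbers $W_j=2^{C_1\nu_j}$ and families of tops $\mathcal T_1\subset\mathcal T_2\subset\cdots$ such that
\[
\sum_{t\in\mathcal T_j}|Q_t|\le W_j|Q_0|
\]
and the following holds. If $Q\in\mathcal G$, $P\in\mathcal P_n$, and $e(P)f_i$ is not $j$-small at $Q$ for some $i$, then there is $t\in\mathcal T_j$ such that $Q\subset Q_t$ and $P-P_t$ is $W_j$-flat on $3Q$.
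\end{Lemma}

\begin{proof}
It suffices to construct a family for fixed $i$ and $j$, and then take unions. Let $\sigma=2^{-j-1}$ and $f=f_i\chi_{\{|f_i|\le A\}}$. For $Q\in\mathcal G$ and $R\in\mathcal D_j(Q)$,
\[
\av{f_i-f}_{1,R}\le3^n2^{n\kappa j}A_0^sA^{1-s}\le\sigma,
\]
if we take $A=2^{C\nu_j}$ with $C$ large. Consider the pairs $(R,P)$ with $P\in\mathcal P_n$ and $R\subset3Q_0$ dyadic, $\ell(R)\le\ell(Q_0)$. Call such a pair \emph{large} if $|\av{e(P)f}_R|>\sigma$. If $e(P)f_i$ is not $j$-small at $Q\in\mathcal G$, then $(R,P)$ is large for some $R\in\mathcal D_j(Q)$.

Put $\eta=\sigma^2/(4A^2)$ and go through the cubes $R$ in order of decreasing size. For each $R$, keep selecting large pairs $(R,P)$ as long as one can be found with
\[
|\av{e(P-P_u)}_R|<\eta
\]
for all previously selected pairs $(R_u,P_u)$ with $R\subset R_u$.

Take any finite set of selected pairs, and let $M$ be the maximum of $|B|^{-1}\sum_{R_u\subset B}|R_u|$ over dyadic cubes $B$. Choose $B$ attaining it, and let
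\[
g=\sum_{R_u\subset B}c_u\,e(P_u)\chi_{R_u},
\]
with $|c_u|=1$ chosen so that $\int fg\ge\sigma M|B|$. Expanding the square,
\[
\|g\|_2^2\le\sum_{R_u\subset B}\Big(|R_u|+2\eta\sum_{R_{u'}\subset R_u}|R_{u'}|\Big)\le(1+2\eta M)M|B|.
\]
By Cauchy-Schwarz, $\sigma^2M\le A^2(1+2\eta M)=A^2+\sigma^2M/2$. Thus $M\le2A^2/\sigma^2$. In particular the selection terminates for each $R$, and $\sum_u|R_u|\le2^{C\nu_j}|Q_0|$.

To each selected pair we attach the tops $(Q_t,P_u)$ for which
\[
\ell(Q_t)=\min\{2^{\kappa j}\ell(R_u),\ell(Q_0)\}\qquad\text{and}\qquad R_u\subset3Q_t.
\]
There are at most $3^n$ of them, so the bound on $\sum|Q_t|$ holds.

Finally, let $(R,P)$ be large with $R\in\mathcal D_j(Q)$. Since the selection at $R$ has terminated, there is $u$ with $R\subset R_u$ and $|\av{e(P-P_u)}_R|\ge\eta$. By Lemma \ref{weyl} and \eqref{scaling}, $P-P_u$ is $2^{C\nu_j}$-flat on $3Q$. Let $Q_t$ be the ancestor of $Q$ with the side length displayed above. Then $3Q_t$ contains $R$, and hence it contains $R_u$. So $(Q_t,P_u)$ is one of our tops.
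\end{proof}

Let $N_j=2^{j+5}W_j$, and let $E^1_j$ be the set of points which lie in $Q_t$ for more than $N_j$ tops $t\in\mathcal T_j$. Then $|E_j^1|\le2^{-j-5}|Q_0|$. We call a dyadic cube $Q\subset Q_0$ \emph{regular} if it is not contained in $E^0\cup\bigcup_jE^1_j$. A regular cube belongs to $\mathcal G$, and for each $j$ it is contained in $Q_t$ for at most $N_j$ tops $t\in\mathcal T_j$.

\subsection{Step 2: Slices of a phase}

Let $P\in\mathcal P_{mn}$, $1\le i\le m$ and $\vec z=(z_l)_{l\ne i}\in(\G^n)^{m-1}$. The slice $P_{i,\vec z}\in\mathcal P_n$ is obtained from $P$ by setting $y_l=z_l$ for $l\ne i$. When $m=1$ there is one value of $\vec z$, and the slice is $P$.

We say that $\vec z\in(3Q)^{m-1}$ is \emph{bad for $(Q,P,i,j)$} if $P_{i,\vec z}-P_t$ is $2W_j$-flat on $3Q$ for some $t\in\mathcal T_j$ with $Q\subset Q_t$.

\begin{Lemma}\label{slices}
There are numbers $V_j=2^{C_2\nu_j}$ with the following property. Let $Q$ be regular, and suppose that for every $i$ the points which are bad for $(Q,P,i,j)$ fill a proportion larger than $2^{-j}$ of $(3Q)^{m-1}$. Then there are $t_1,\dots,t_m\in\mathcal T_j$ such that
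\begin{equation}\label{resonant}
Q\subset\bigcap_{l=1}^mQ_{t_l}
\qquad\text{and}\qquad
P-\sum_{l=1}^mP_{t_l}(y_l)\ \text{ is $V_j$-flat on }(3Q)^m.
\end{equation}
\end{Lemma}

\begin{proof}
Fix $i$. There are at most $N_j$ possible tops and $2W_j$ possible denominators. So we can find a top $t_i$ with $Q\subset Q_{t_i}$, an integer $q_i\le2W_j$, and a set $Z_i\subset(3Q)^{m-1}$ of proportion at least $2^{-C\nu_j}$, with this property. For $\vec z\in Z_i$, the polynomial $q_i(P_{i,\vec z}-P_{t_i})$ is the sum of a $1$-rational polynomial and a polynomial whose oscillation on $3Q$ is at most $4W_j^2$.

Put $\widetilde P=P-\sum_lP_{t_l}(y_l)$. Its slice $\widetilde P_{i,\vec z}$ differs from $P_{i,\vec z}-P_{t_i}$ by a constant. By \eqref{scaling} there is an integer $k\le C\nu_j$ such that a polynomial with oscillation at most $4W_j^2$ on $3Q$ has oscillation at most $1/10$ on subcubes of side $2^{-k}\ell(Q)$. If $\G=\Z$ and $\ell(Q)<2^k$, every polynomial is $2^{C\nu_j}$-flat on $(3Q)^m$ and we are done. Otherwise, fix a dyadic $R\subset Q$ of side $2^{-k}\ell(Q)$. For $\vec z\in Z_i$ we have $|\av{e(q_i\widetilde P_{i,\vec z})}_R|\ge1/2$. Therefore
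\[
\frac1{|3Q|^{m-1}}\int_{(3Q)^{m-1}}\big|\av{e(q_i\widetilde P_{i,\vec z})}_R\big|^2\,d\vec z\ge2^{-C\nu_j}.
\]
Expand the square as a double average over $R$, and cut $(3Q)^{m-1}$ into cubes of side $\ell(R)$. By the triangle inequality there are a point $a_i\in R\cap\G^n$ and a cube $B\subset(3Q)^m$ of side $\ell(R)$ such that
\[
|\av{e(q_iD_i)}_B|\ge2^{-C\nu_j},
\qquad\text{where}\qquad
D_i(\vec y)=\widetilde P(\vec y)-\widetilde P(\vec y)\big|_{y_i=a_i}.
\]
By Lemma \ref{weyl} and \eqref{scaling}, $D_i$ is $2^{C\nu_j}$-flat on $(3Q)^m$. This holds for each $i$, and
\[
\widetilde P(\vec y)=\widetilde P(a_1,\dots,a_m)+\sum_{i=1}^mD_i(a_1,\dots,a_{i-1},y_i,\dots,y_m).
\]
Hence $\widetilde P$ is $2^{C\nu_j}$-flat on $(3Q)^m$.
\end{proof}

We call $(Q,P)$ \emph{$j$-resonant} if \eqref{resonant} holds for some $t_1,\dots,t_m\in\mathcal T_j$. This property persists when $j$ increases and when $Q$ is replaced by a dyadic subcube. By convention no pair is $0$-resonant, and every $\vec z$ is bad for $j=0$. Set
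\[
\gamma_j=2^{-j}\quad\text{if }m=1,\qquad\qquad\gamma_j=2^{-j/s'}\quad\text{if }m\ge2.
\]
We claim that if $Q$ is regular, $j\ge0$, and $(Q,P)$ is not $j$-resonant, then
\begin{equation}\label{gain}
S_P(Q,Q')\le C\gamma_j\qquad\text{for every child $Q'$ of $Q$.}
\end{equation}
For $j=0$ this is \eqref{one}. For $j\ge1$, Lemma \ref{slices} provides an $i$ for which the bad points have proportion at most $2^{-j}$. If $\vec z$ is not bad, then $e(P_{i,\vec z})f_i$ is $j$-small at $Q$ by Lemma \ref{tops}. So by \eqref{onesmall} these points contribute at most $C2^{-j}$. When $m=1$ there are no bad points. When $m\ge2$ they contribute at most $C2^{-j/s'}$, by the size of $K$ and H\"older's inequality in $\vec z$. This proves \eqref{gain}.

\subsection{Step 3: The exceptional set}

A \emph{model of level $j$} is a phase
\[
\Phi(\vec y)=r(\vec y)+\sum_{l=1}^mP_{t_l}(y_l),
\]
together with the data $t_1,\dots,t_m,q,r$, subject to the following conditions. The $t_l$ belong to $\mathcal T_j$, and $Q_\Phi=\bigcap_lQ_{t_l}$ is a regular cube. Also $q\le V_j$, and $r\in\mathcal P_{mn}$ is $q$-rational with coefficients in $[0,1)$.

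The cube $Q_\Phi$ is one of the $Q_{t_l}$. Once that top is chosen, each of the others can be chosen in at most $N_j$ ways. Hence
\begin{equation}\label{count}
\sum_{\Phi\text{ of level }j}|Q_\Phi|\le mN_j^{m-1}V_j^CW_j|Q_0|\le2^{C\nu_j}|Q_0|.
\end{equation}

Fix a model and an index $i$. Let $\vec b=(b_l)_{l\ne i}$ range over $(\{0,\dots,q-1\}^n)^{m-1}$, and let $\E_{\vec b}$ denote the average over this set. Put $\mu_{q,b}=q^n\chi_{b+q\Z^n}$, to be read as $1$ when $\G=\R$. Define a tuple $\vec g^{\,\vec b}$ by
\[
g_i^{\vec b}=e(P_{t_i}+r_{i,\vec b})f_i,
\qquad
g_l^{\vec b}=\mu_{q,b_l}\,e(P_{t_l})f_l\quad(l\ne i).
\]
If $\vec z\equiv\vec b\pmod q$, then $r_{i,\vec z}-r_{i,\vec b}$ is $1$-rational. It follows that, as functions on $(\G^n)^m$,
\begin{equation}\label{split}
e(\Phi)\vec f=\E_{\vec b}\;\vec g^{\,\vec b}.
\end{equation}

We apply Lemma \ref{tree} to the tuple $\vec g^{\,\vec b}$, with $Q_*=Q_\Phi$, $\lambda_i=A_0$ and $\Lambda=\lceil C_3\nu_j\rceil$. We do so for every model of level $j$, every $i$ and $\vec b$, and every choice of powers of two $\lambda_l\in[1,2q^nA_0]$, $l\neq i$. Each time we use both $0$ and $j-1$ as the smallness parameter. This amounts to at most $2^{C\nu_j}$ applications for each model. Let $E_j^2$ be the union of all the resulting sets. By \eqref{count}, if $C_3$ is large then
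\[
|E_j^2|\le2^{-j-5}|Q_0|.
\]

The values of $\lambda_l$ that we shall need depend on the point. For $x\in Q_0$, let $\lambda_{l,q,b}(x)$ be the least number among $1,2,4,\dots$ such that
\[
\av{\mu_{q,b}f_l}_{1,3Q}\le\lambda_{l,q,b}(x)
\qquad\text{whenever }x\in Q\in\mathcal G\text{ and }\ell(Q)\ge q.
\]
Clearly $\lambda_{l,q,b}\le2q^nA_0$. On average over the classes it is much smaller.

\begin{Lemma}\label{classes}
There is a set $E_j^3$, with $|E_j^3|\le2^{-j-5}|Q_0|$, such that
\[
\E_b\,\lambda_{l,q,b}(x)^s\le C\nu_j^2
\]
for all $x\in Q_0\setminus E_j^3$, all $l$ and all $q\le V_j$.
\end{Lemma}

\begin{proof}
This is trivial for $\G=\R$, so let $\G=\Z$. Fix $l$, $q$ and a power of two $\lambda\in[1,2q^nA_0]$. For each $b$, let $\mathcal B_b$ consist of the maximal cubes $Q\in\mathcal G$ with $\ell(Q)\ge q$ and $\av{\mu_{q,b}f_l}_{1,3Q}>\lambda$. Since $\ell(Q)\ge q$, we have $\av{\mu_{q,b}}_{3Q}\le C$. H\"older's inequality then gives $\av{\mu_{q,b}|f_l|^s}_{3Q}\ge\lambda^s/C$. By the weak type $(1,1)$ of the maximal operator, for every dyadic $B$,
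\[
\lambda^s\sum_{Q\in\mathcal B_b,\ Q\subset B}|Q|\le C\int_{3B}\mu_{q,b}|f_l|^s.
\]
Set $c_Q=\lambda^sq^{-n}\#\{b:Q\in\mathcal B_b\}$. Averaging in $b$ and using $\E_b\,\mu_{q,b}=1$, we get
\[
\sum_{Q\subset B}c_Q|Q|\le C|B|\qquad\text{for all }B\in\mathcal G.
\]
For the other dyadic cubes $B\subset Q_0$ the left side vanishes, since they contain no cube of $\mathcal G$. Thus $(c_Q)$ is a Carleson sequence. By the John-Nirenberg lemma for such sequences, the function
\[
\sum_Qc_Q\chi_Q(x)=\lambda^s\,q^{-n}\#\{b:\lambda_{l,q,b}(x)>\lambda\}
\]
is at most $C\Lambda$ outside a subset of $Q_0$ of measure $2^{-\Lambda}|Q_0|$. There are at most $2^{C\nu_j}$ triples $(l,q,\lambda)$, so we can take $\Lambda=C\nu_j$ and remove all these sets. Summing over the at most $C\nu_j$ values of $\lambda$ gives the lemma.
\end{proof}

We define
\[
E=E^0\cup\bigcup_{j\ge1}\big(E_j^1\cup E_j^2\cup E_j^3\big).
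\]
Then $|E|\le(\frac18+\frac3{32})|Q_0|\le|Q_0|/2$.

\subsection{Step 4: Summation over the scales}

Let $R\subset Q_0$ be a dyadic cube containing a point $x\notin E$, and let $P\in\mathcal P_{mn}$. Let $Q_0\supset Q_1\supset\dots\supset Q_L=R$ be the chain of consecutive dyadic cubes from $Q_0$ to $R$. They are all regular. In particular $\pi(R)\le A_0^m$, and it remains to show that $S_P(Q_0,R)\le C\Gamma_s$.

For $k<L$, let $j(k)$ be the least $j$ for which $(Q_k,P)$ is $j$-resonant, and $j(k)=\infty$ if there is none. The sequence $j(k)$ is non-increasing. If $j(k)=\infty$, then $S_P(Q_k,Q_{k+1})=0$ by \eqref{gain}. For a finite value $j\ge1$, the indices with $j(k)=j$ form an interval $k_1\le k<k_2$. We shall prove that
\begin{equation}\label{block}
S_P(Q_{k_1},Q_{k_2})\le C\nu_j^{2m-1}\gamma_j.
\end{equation}
This suffices, by \eqref{triangle}. Indeed, the sum of the right side over $j$ is at most $Cs'$ when $m=1$. When $m\ge2$ it is
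\[
C(s')^{2m-1}\sum_{j\ge1}j^{2m-1}2^{-j/s'}\le C(s')^{4m-1}.
\]

\medskip

\noindent\textbf{Replacing the phase by a model.}
Since $(Q_{k_1},P)$ is $j$-resonant, there is a model $\Phi$ of level $j$ with $Q_{k_1}\subset Q_\Phi$ such that
\[
P=\Phi+P'+(\text{a $1$-rational polynomial}),\qquad\|P'\|_{(3Q_{k_1})^m}\le V_j.
\]
By \eqref{scaling}, $\|P'\|_{(3Q_k)^m}\le C2^{k_1-k}V_j$ for $k\ge k_1$.

Discard from the interval its first $\lceil C_4\nu_j\rceil$ indices. If $\G=\Z$, discard also those with $\ell(Q_k)<V_j$. At most $C\nu_j$ indices are lost. None of the corresponding pairs $(Q_k,P)$ is $(j-1)$-resonant, so by \eqref{gain} they contribute at most $C\nu_j\gamma_j$ in total.

The remaining indices form an interval $k_3\le k<k_4$, which we may assume to be nonempty. If $C_4$ is large, then
\begin{equation}\label{tiny}
\sum_{k_3\le k<k_4}\|P'\|_{(3Q_k)^m}\le2^{-j}.
\end{equation}
On $(3Q_k)^m$ the function $e(P')$ differs from the unimodular constant $e(P'(x,\dots,x))$ by at most $2\pi\|P'\|_{(3Q_k)^m}$. From \eqref{one}, \eqref{tiny} and \eqref{triangle} we obtain
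\begin{equation}\label{tomodel}
\begin{aligned}
S_P(Q_{k_3},Q_{k_4})&\le S_\Phi(Q_{k_3},Q_{k_4})+C2^{-j}\\
&\le S_\Phi(Q_\Phi,Q_{k_3})+S_\Phi(Q_\Phi,Q_{k_4})+C2^{-j}.
\end{aligned}
\end{equation}

\medskip

\noindent\textbf{Most residue classes are small.}
Let $Q=Q_{k_4-1}$. The pair $(Q,P)$ is not $(j-1)$-resonant. So there is an $i$ for which the points that are bad for $(Q,P,i,j-1)$ have proportion at most $2^{1-j}$. For $j\geq2$ this is Lemma \ref{slices}, and for $j=1$ it is trivial. We use the decomposition \eqref{split} with this $i$.

Call $\vec b$ \emph{good} if its residue class contains a point of $(3Q)^{m-1}$ which is not bad. Since $\ell(Q)\ge q$, all the classes occupy comparable portions of $(3Q)^{m-1}$. Hence the proportion of classes which are not good is at most $C2^{-j}$. If $m=1$ and $j\ge2$, the only class is good.

We claim that, if $\vec b$ is good,
\begin{equation}\label{ancestors}
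g_i^{\vec b}\ \text{ is $(j-1)$-small at every dyadic $Q'$ with }Q\subset Q'\subset Q_0.
\end{equation}
Suppose not. By Lemma \ref{tops} there is $t\in\mathcal T_{j-1}$ with $Q'\subset Q_t$ such that $P_{t_i}+r_{i,\vec b}-P_t$ is $W_{j-1}$-flat on $3Q'$, and hence on $3Q$. Let $\vec z\in(3Q)^{m-1}$ be any point in the class of $\vec b$. By \eqref{tiny}, $P_{i,\vec z}$ differs from $P_{t_i}+r_{i,\vec b}$ by a $1$-rational polynomial plus a polynomial of oscillation at most $1$ on $3Q$. So $P_{i,\vec z}-P_t$ is $2W_{j-1}$-flat on $3Q$, that is, $\vec z$ is bad. This contradicts the goodness of $\vec b$ and proves \eqref{ancestors}.

\medskip

\noindent\textbf{Conclusion.}
Let $k\in\{k_3,k_4\}$. Every dyadic $Q'$ with $Q_k\subsetneq Q'\subset Q_\Phi$ contains $Q$. It therefore belongs to $\mathcal G$, contains $x$, and has side at least $q$. Consider Lemma \ref{tree} for $\vec g^{\,\vec b}$ with
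\[
\lambda_i=A_0,\qquad\lambda_l=\lambda_{l,q,b_l}(x)\quad(l\ne i),
\]
and with smallness parameter $j-1$ if $\vec b$ is good and $0$ otherwise. By the above and \eqref{ancestors}, $Q_k$ is accessible from $Q_\Phi$. This is one of the applications made in Step 3, and $x\notin E_j^2$. Hence
\[
S(\vec g^{\,\vec b};Q_\Phi,Q_k)\le C\nu_j\,\theta_{\vec b}\prod_{l\ne i}\lambda_{l,q,b_l}(x),
\]
where $\theta_{\vec b}=2^{1-j}$ for good $\vec b$ and $\theta_{\vec b}=1$ otherwise. We have $(\E_{\vec b}\,\theta_{\vec b}^{s'})^{1/s'}\le C\gamma_j$. Now \eqref{split}, H\"older's inequality and Lemma \ref{classes} give
\[
S_\Phi(Q_\Phi,Q_k)\le C\nu_j\gamma_j\prod_{l\ne i}\big(\E_b\,\lambda_{l,q,b}(x)^s\big)^{\frac1s}\le C\nu_j^{2m-1}\gamma_j.
\]
Inserting this in \eqref{tomodel} and adding the discarded indices, we get \eqref{block}. Proposition \ref{local} is proved. \qed

\subsection{Step 5: The sparse bound}

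We finish with the recursion of \cite{Ler}. Given a dyadic cube $Q_0$, consider the maximal dyadic cubes contained in the set $E$ of Proposition \ref{local}. Their total measure is at most $|Q_0|/2$. If $R$ is one of them, its parent is not contained in $E$. So the proposition, \eqref{triangle} and \eqref{one} give $S^*(Q_0,R)\le C\Gamma_s\pi(Q_0)$.

Repeat the construction inside each of these cubes. We obtain a sparse family $\mathcal S(Q_0)$ of subcubes of $Q_0$, which contains $Q_0$. A dyadic cube $R\subset Q_0$ is not contained in the exceptional set of the smallest member of $\mathcal S(Q_0)$ that contains it. By \eqref{triangle},
\begin{equation}\label{iterated}
S^*(Q_0,R)+\pi(R)\le C\Gamma_s\sum_{Q\in\mathcal S(Q_0),\ Q\supset R}\pi(Q).
\end{equation}

Choose a power of two $L\ge2$ such that all the $f_i$ are supported in $[-L/2,L/2]^n$. Let $\mathcal S$ be the union of the families $\mathcal S(Q_0)$, where $Q_0$ runs over the $2^n$ dyadic cubes of side $L$ with a vertex at the origin, together with all the ancestors of these $2^n$ cubes. This family is sparse.

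Let $x$ belong to one of the cubes $Q_0$. If $\epsilon\ge L$, the integral in \eqref{defC} is at most $C\pi(Q_0)$, by the size of $K$. If $\epsilon<L$, let $R$ be the smallest dyadic cube containing $x$ with $\ell(R)\ge\epsilon$. The set $\{\rho\le\epsilon\}$ is contained in $(3R)^m$, and $\rho\ge\ell(R)/2$ on the rest of $(3R)^m$. The integral is therefore at most $S^*(Q_0,R)+C\pi(R)$, and \eqref{iterated} applies.

Finally, let $x\notin[-L,L)^n$, and let $Q\in\mathcal S$ be the smallest cube containing $x$. Then $\rho\ge\ell(Q)/4$ on the support of $\vec f$, which lies in $(3Q)^m$. Hence $\mathcal C_d(\vec f\,)(x)\le C\pi(Q)$. In every case \eqref{sparse} holds, and Theorem \ref{main} is proved. \qed

\end{document}
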